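\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\G}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Mgn}{\overline{M}_{g,n}}
\newcommand{\git}{/\!\!/}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\ke}{\varepsilon}

\begin{document}
\title[Quasimap classes of convex targets]{Higher genus quasimap classes of convex targets are Hodge classes}
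\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov-Witten classes are conjectured to be tautological. If so, they are Hodge classes and vanish in odd degree. We prove these two consequences, in every genus and with arbitrary insertions, for all smooth zero loci of convex bundles on projective GIT quotients of vector spaces by reductive groups, and for their quasimap theories. In genus one this proves the conjecture for these targets. In higher genus the conjecture itself remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $X$ be a smooth complex projective variety. For $2g-2+n>0$, a curve class $\beta$, classes $\delta_i\in H^*(X,\QQ)$ and integers $a_i\geq 0$, the \emph{Gromov-Witten class}
\begin{equation}\label{classes}
\Omega_{g,n,\beta}^{a}(\delta_1,\dots,\delta_n)=f_*\Big([\Mgn(X,\beta)]^{\mathrm{vir}}\cap\prod_{i=1}^n ev_i^*(\delta_i)\psi_i^{a_i}\Big)
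\end{equation}
lies in $H^*(\Mgn,\QQ)$. Here $f$ is the map to the moduli space of stable curves. A GIT presentation of $X$ gives similar classes for each stability parameter $\ke\geq 0+$ of quasimap theory \cite{CKM}.

Ciocan-Fontanine and Kim \cite{CK} began the comparison of these classes in higher genus, with mirror symmetry in view. Their main compact examples are the \emph{convex targets}, that is, the zero loci of convex bundles on GIT quotients. The comparison was completed by Zhou \cite{Zhou}. It does not say which part of $H^*(\Mgn)$ the classes occupy, and that is the question studied here.

\subsection{Conjectures}
The expected answer is due to Levine and Pandharipande \cite{LP}. The form with arbitrary insertions appears in \cite{ABPZ,MR}.

\begin{Conj}\label{taut}
For every smooth projective $X$, the classes \eqref{classes} are tautological.
\end{Conj}

The $\delta_i$ may have any Hodge type, and $\Mgn$ has odd cohomology, beginning with $H^{11}(\overline M_{1,11})$. So Conjecture \ref{taut} contains the following vanishing statement, for which Maulik and Ranganathan \cite{MR} note the lack of a geometric explanation.

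\begin{Conj}\label{hodge}
For every smooth projective $X$, the classes \eqref{classes} are Hodge classes, that is, they lie in $\bigoplus_p H^{2p}(\Mgn,\QQ)\cap H^{p,p}$. In particular their components of odd degree are zero.
\end{Conj}

Neither statement follows from the axioms of a Cohomological Field Theory \cite{PZ}. Conjecture \ref{taut} is known for toric varieties and homogeneous spaces \cite{GP}, for curves \cite{FP,Janda}, and for complete intersections in projective space \cite{ABPZ}. In \cite{MR} it is proved for varieties with a normal crossings degeneration whose strata satisfy it. These include toric complete intersections whose Newton polytopes have regular unimodular triangulations. We do not know such a degeneration for a general convex target.

\subsection{Results}
The precise definition of a convex target is in \S\ref{quotients}.

\begin{Thm}\label{main}
Let $Y=V\git_\theta\G$ be a smooth projective GIT quotient of a vector space by a reductive group, let $E$ be a convex representation of $\G$, and let $X\subset Y$ be the zero locus of a transverse section of the associated bundle. Then Conjecture \ref{hodge} holds for $X$.
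\end{Thm}

There is no hypothesis on the dimension or the canonical class of $X$. The theorem covers smooth complete intersections of nef divisors in smooth projective toric varieties, with no condition on the polytopes. It also covers zero loci of sums of Schur powers of the dual tautological bundles on products of Grassmannians, such as Fano schemes of linear spaces in general complete intersections.

\begin{Cor}\label{cor}
Let $X$ be as in Theorem \ref{main}.

$(i)$ If $X=W\git\G$ is a quasimap target as in \S\ref{quotients}, then its $\ke$-quasimap classes are Hodge classes for all $\ke\geq0+$.

$(ii)$ The restriction of a class \eqref{classes} to any boundary stratum $\prod_v\overline M_{g_v,n_v}$ is a sum of tensor products of Hodge classes.

$(iii)$ Conjecture \ref{taut} holds for $X$ when $g=1$, and when $g=2$ and $n<20$.
\end{Cor}

The proof also gives a statement for an arbitrary ambient variety. For a subvariety $i:X\hookrightarrow Y$, let $H^*_{\mathrm{alg}}(Y)\subset H^*(Y,\QQ)$ be the span of the algebraic cycles, and put
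\begin{equation}\label{Hprime}
H'(X)=i^*H^*_{\mathrm{alg}}(Y)+\ker\big(i_*:H^*(X,\QQ)\to H^*(Y,\QQ)\big).
\end{equation}

\begin{Thm}\label{ample}
Let $Y$ be any smooth projective variety, and let $X$ be the zero locus of a transverse section of an ample, globally generated vector bundle on $Y$. The classes \eqref{classes} with all $\delta_i\in H'(X)$ are Hodge classes.
\end{Thm}

These results fall short of Conjecture \ref{taut} in two ways. They do not cover all targets, and in higher genus they do not show that the Hodge classes obtained are tautological.

\subsection{Method and credits}
The Gromov-Witten classes factor through the monodromy coinvariants of $H^*(X)^{\otimes n}$. This use of monodromy goes back to Janda \cite{Janda} and to Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ}, who work with a known monodromy group. We do not compute the group. We show instead that an open subgroup of the Galois group acts on the coinvariants by triangular matrices. The tools are Brylinski's Radon transform \cite{Bry} and the description of the fibers of a variation of GIT by Luna slices, as in \cite{Th}.

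The last step uses that $\Mgn$ is smooth and proper over $\ZZ$. The idea of constraining its cohomology through this fact and Minkowski's theorem is in van den Bogaart and Edixhoven \cite{BE}.

\section{Targets and classes}

\subsection{Quotients}\label{quotients}
Let $V$ be a representation of a complex reductive group $\G$, and let $\theta$ be a character of $\G$. We assume that $V^{ss}=V^s\neq\emptyset$, that $\G$ acts freely on $V^s$, and that $Y=V\git_\theta\G$ is projective.

A representation $E\neq0$ gives a bundle $\cE=V^s\times_\G E$ on $Y$. We call $E$ \emph{convex} if, at each point of $V^s$, the values of the equivariant polynomial maps $V\to E$ span $E$. A \emph{convex target} is the zero locus $X$ of a section of $\cE$ transverse to the zero section. Suppose the section comes from an equivariant map whose zero scheme $W\subset V$ has codimension $\dim E$. Then $X=W\git\G$ is a target for the quasimap theory of \cite{CKM}.

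The data $(V,\G,\theta,E)$, and hence $(Y,\cE)$, are defined over $\Qbar\subset\CC$.

\subsection{Two properties of the classes}\label{properties}
Fix $(g,n,\beta,a)$ and write $\Omega:H^*(X)^{\otimes n}\to H^*(\Mgn)$ for the map \eqref{classes}. We need two standard facts about virtual classes \cite{Beh,BF}.

\begin{itemize}
\item[(A)] $\Omega$ is induced by an algebraic cycle on $X^n\times\Mgn$ with rational coefficients. If $X$ is defined over a number field, then the cycle is defined over a finite extension.
\item[(D)] In a smooth projective family, $\Omega$ is unchanged by parallel transport of $\beta$ and the insertions.
\end{itemize}

Suppose $\Omega\neq0$. By (D), the monodromy orbit of $\beta$ consists of effective classes of one degree, so it is finite. Thus $\Omega$ is invariant under a subgroup of finite index in the monodromy group.

\section{Galois actions}

\subsection{Conventions}
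Fix $(g,n)$. Choose a smooth projective variety $M$ over $\QQ$ with a generically finite surjection onto $\Mgn$, and a prime $\ell$ at which $M$ has good reduction. \'Etale sheaves and Galois representations have coefficients in $\Ql$.

The representation $H^j(\Mgn,\Ql)$ of $\Gal(\Qbar/\QQ)$ embeds in $H^j(M,\Ql)$, so it is crystalline at $\ell$ \cite{Fal} and pure of weight $j$. It is unramified at every other prime, since $\Mgn$ is a smooth proper Deligne-Mumford stack over $\ZZ$, see \cite[\S3]{BE}.

A Galois representation of a number field is \emph{potentially triangular} if some open subgroup preserves a complete flag. This property passes to subquotients and Tate twists. A \emph{constituent} is a Jordan-H\"older factor. The word \emph{geometric} refers to base change to $\Qbar$.

\subsection{The cohomology of $\Mgn$}

\begin{Prop}\label{levelone}
Let $k$ be a number field and let $U\neq 0$ be a potentially triangular $\Gal(\Qbar/k)$-subrepresentation of $H^j(\Mgn,\Ql)$. Then $j$ is even, and over a finite extension of $k$ all constituents of $U$ equal $\Ql(-j/2)$.
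\end{Prop}

\begin{proof}
Choose an open normal subgroup $\Pi\subset\Gal(\Qbar/\QQ)$ which preserves a complete flag in $U$. Let $\xi$ be a constituent of $U|_\Pi$. It occurs in the restriction of some constituent $R$ of the $\Gal(\Qbar/\QQ)$-representation $H^j(\Mgn,\Ql)$. By Clifford's theorem, $R|_\Pi$ is a sum of conjugates of the character $\xi$. So if $A\subset GL(R)$ is the Zariski closure of the Galois image, its identity component $A^0$ is a torus.

Every representation of $A$ is a subquotient of a sum of tensor products of copies of $R$ and $R^\vee$. As a Galois representation it is therefore crystalline at $\ell$ and unramified elsewhere. Apply this to the regular representation of $A/A^0$. A crystalline representation with finite image is unramified. Hence $A/A^0$ is the Galois group of an everywhere unramified extension of $\QQ$, and is trivial by Minkowski's theorem.

So $A$ is a torus and $R$ is a character. A crystalline character of $\Gal(\Ql/\QQ_\ell)$ agrees on inertia with a power of the cyclotomic character. Thus some twist $R(m)$ is everywhere unramified, hence trivial. Purity gives $j=2m$.
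\end{proof}

\subsection{Arithmetic and geometric monodromy}
Let $S$ be a smooth geometrically connected variety over a number field $k$, and let $\cL$ be a lisse sheaf on $S$. Let $A$ and $\Gamma$ be the Zariski closures of the images of $\pi_1(S)$ and $\pi_1(S_{\Qbar})$ acting on a stalk. The group $\Gamma$ is normal in $A$.

\begin{Lemma}\label{groups}
$(i)$ If every constituent of $\cL$ is geometrically irreducible, then $A^0/\Gamma^0$ is solvable.

$(ii)$ Suppose that $\cL$ is irreducible over every finite extension of $k$, and that its stalk at some closed point is potentially triangular. Then $\cL$ is geometrically irreducible.
\end{Lemma}

\begin{proof}
$(i)$ Semisimplifying $\cL$ divides $A$ by a unipotent group, so we may assume that $\cL$ is semisimple and $A$ is reductive. Let $D$ be the product of those simple factors of the derived group of $A^0$ which are not contained in $\Gamma$. Then $D$ is normal in $A$ and $D\cap\Gamma$ is finite. For $\gamma\in\Gamma$, the map $d\mapsto[\gamma,d]$ sends the connected group $D$ into $D\cap\Gamma$, so it is constant. Thus $D$ commutes with $\Gamma$. By Schur's lemma $D$ acts by scalars on each constituent, and so $D=1$. Hence $A^0/\Gamma^0$ is abelian.

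$(ii)$ The group $A$ is reductive. After enlarging $k$, the point is rational and $A/\Gamma$ is connected. The Galois group of the point has dense image in $A/\Gamma$. So $A/\Gamma$ is solvable, hence a torus, and $A=\Gamma\cdot T$ where $T$ is the connected center of $A^0$.

The group $\Gamma$ acts on $T$ through a finite quotient. So $T=T'\cdot[\Gamma,T]$, where $T'$ is the identity component of the fixed subgroup. As $[\Gamma,T]\subset\Gamma$, we get $A=\Gamma\cdot T'$ with $T'$ central in $A$. Then $T'$ acts by scalars, and $\Gamma$ acts irreducibly.
\end{proof}

\section{Monodromy of zero loci}\label{monodromy}

\subsection{The universal family}\label{universal}
Let $Y$ be a smooth, projective, geometrically connected variety over a number field $k$. Let $\cE$ be a globally generated bundle of rank $r\geq1$. Choose a vector space $B$ of dimension $N+1\geq3$ with a surjection onto $H^0(Y,\cE)$. Projective bundles parametrize lines. The bundle $\cO(1)$ on $P=\PP(\cE^\vee)$ defines a morphism
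$$\varphi:P\longrightarrow\PP(B^\vee).$$
We impose one condition on it.

\begin{itemize}
\item[(F)] For each $\Qbar$-point $y$, the rational cohomology of $\varphi^{-1}(y)$ is spanned by components of Chern characters of vector bundles on the reduced fiber, defined over $\Qbar$.
\end{itemize}

Under (F), the $\ell$-adic cohomology of the fiber over any closed point is potentially triangular. Finite morphisms satisfy (F).

Let $\cX\subset Y\times\PP(B)$ be the universal zero locus. Let $S\subset\PP(B)$ be the dense open set of transverse sections. The cohomology groups of the fibers $X_s$, in all degrees, form a lisse sheaf $\cH$ on $S$. Let $\cH_{\mathrm{var}}\subset\cH$ be the subsheaf with stalks $\ker i_*$.

\begin{Lemma}\label{variable}
We have $H^*(X_s)=i^*H^*(Y)\oplus\ker i_*$, and no geometric constituent of $\cH_{\mathrm{var}}$ is constant.
\end{Lemma}

\begin{proof}
Since $\cE$ is globally generated, $\cX$ is a projective bundle over $Y$. Its cohomology is generated by $H^*(Y)$ and the hyperplane class of $\PP(B)$. By the theorem of the fixed part \cite[4.1.1]{Del}, the monodromy invariants in $H^*(X_s)$ are therefore $i^*H^*(Y)$. The monodromy representation is semisimple \cite[4.2.6]{Del} and preserves the Poincar\'e pairing. So the orthogonal complement of the invariants is the sum of the nontrivial irreducible summands. By the projection formula this complement is $\ker i_*$.
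\end{proof}

\subsection{The Radon transform}
Let $q$ and $p$ be the projections of the incidence divisor in $\PP(B^\vee)\times\PP(B)$ to the first and second factor. Put
$$\mathrm{Rad}(K)=Rp_*q^*K[N-1].$$
We use the following theorem of Brylinski \cite{Bry}, see also \cite[Chapter IV]{KW}.

\begin{Thm}\label{radon}
Over $\Qbar$, for $K$ perverse, the perverse cohomology sheaves ${}^pH^b(\mathrm{Rad}\,K)$ with $b\neq0$ are constant. The functor ${}^pH^0\circ\mathrm{Rad}$ induces an equivalence between the abelian categories of perverse sheaves on $\PP(B^\vee)$ and on $\PP(B)$, each taken modulo the constant perverse sheaves.
\end{Thm}

In particular, if $K$ is geometrically irreducible, then each ${}^pH^b(\mathrm{Rad}\,K)$ has at most one nonconstant geometric constituent, counted with multiplicity.

\subsection{Geometric irreducibility}

\begin{Prop}\label{irreducible}
Assume \emph{(F)}. Over a finite extension of $k$, every constituent of $\cH_{\mathrm{var}}$ is geometrically irreducible.
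\end{Prop}

\begin{proof}
Let $K_1,\dots,K_m$ be the constituents of the perverse cohomology sheaves of $R\varphi_*\Ql$. Their number is bounded by the geometric length. So after enlarging $k$ we may assume that they stay irreducible over all finite extensions. Then $K_t$ is the intermediate extension of a shifted lisse sheaf $\cL_t$ on a smooth, geometrically connected, locally closed subvariety $Z_t$.

By the decomposition theorem \cite[6.2.5]{BBD}, the perverse truncation triangles of $R\varphi_*\Ql$ split over $\Qbar$, and so do the Jordan-H\"older filtrations of its perverse cohomology sheaves. All connecting maps on geometric stalks therefore vanish. Hence, for a closed point $y\in Z_t$, the Galois representation $(\cL_t)_{\bar y}$ is a subquotient of $H^*(\varphi^{-1}(\bar y),\Ql)$. By (F) and Lemma \ref{groups}$(ii)$, each $K_t$ is geometrically irreducible.

Let $\cD\subset P\times\PP(B)$ be the pull-back of the incidence divisor, with projection $h:\cD\to\PP(B)$. It is smooth over $S$. Proper base change gives
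$$Rh_*\Ql[N-1]=\mathrm{Rad}(R\varphi_*\Ql).$$
So each constituent of $R^jh_*\Ql|_S$ is, up to shift, a constituent of some ${}^pH^b(\mathrm{Rad}\,K_t)|_S$. By Theorem \ref{radon}, it has at most one nonconstant geometric constituent.

Finally, the projection
$$(P\times S)\setminus\cD\longrightarrow(Y\times S)\setminus\cX$$
is a bundle of affine spaces of dimension $r-1$. The two sides have the same direct images with compact support on $S$, up to a shift and a Tate twist. By the long exact sequences of the two pairs, each constituent of $\cH$ is either geometrically constant or a twist of a constituent of some $R^jh_*\Ql|_S$. In both cases it has at most one nonconstant geometric constituent. A constituent of $\cH_{\mathrm{var}}$ has no constant one, by Lemma \ref{variable}. So it is geometrically irreducible.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Overview}
We first show that (F) implies the Hodge property for insertions in $H'(X)$. We then verify (F) for convex bundles on GIT quotients, where $H'(X)$ is the whole cohomology.

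\subsection{From (F) to Hodge classes}

\begin{Prop}\label{criterion}
Let $(Y,\cE)$ be as in \S\ref{universal} and satisfy \emph{(F)}. Let $X\subset Y_\CC$ be the zero locus of a transverse section. Then $\Omega(H'(X)^{\otimes n})$ consists of Hodge classes.
\end{Prop}

\begin{proof}
The space $S(\CC)$ is connected, and parallel transport preserves $H'$. By (D) we may assume that $X=X_s$ with $s\in S(k)$. Enlarge $k$ so that Proposition \ref{irreducible} applies, and so that the cycle in (A) and a set of cycles spanning $H^*_{\mathrm{alg}}(Y)$ are defined over $k$.

The spaces $H'(X_s)\otimes\Ql$ form a lisse sheaf, the direct sum of $\cH_{\mathrm{var}}$ and of Tate twists of the constant sheaf. Let $A$ and $\Gamma$ be its monodromy groups. By Lemma \ref{groups}$(i)$, the group $A^0/\Gamma^0$ is solvable.

By \S\ref{properties}, the map $\Omega$ is invariant under a subgroup of finite index in $\pi_1(S(\CC),s)$, and hence under $\Gamma^0$. So it factors through the $\Gamma^0$-coinvariants of $H'(X)^{\otimes n}\otimes\Ql$. The group $\Gal(\Qbar/k)$ acts on the coinvariants through $A/\Gamma^0$, by means of the rational point $s$. By the Lie-Kolchin theorem this action is potentially triangular.

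Let $U\subset H^j(\Mgn,\QQ)$ be the degree $j$ part of $\Omega(H'(X)^{\otimes n})$, and suppose $U\neq0$. By (A), the map $\Omega$ is Galois equivariant up to a Tate twist. So $U\otimes\Ql$ is a potentially triangular subrepresentation. By Proposition \ref{levelone}, $j$ is even, and all Hodge-Tate weights of $U\otimes\QQ_\ell$ equal that of $\QQ_\ell(-j/2)$.

View $U$ inside $H^j(M,\QQ)$. It is built from the cohomology of smooth projective $k$-varieties using cycle classes, kernels and images of algebraic correspondences, sums and tensor products. Faltings' comparison between $\ell$-adic and de Rham cohomology is compatible with these operations \cite{Fal}. So $U$ is a Hodge substructure whose Hodge numbers are its Hodge-Tate numbers. It is therefore of type $(j/2,j/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ample}]
Spread out $Y$, the bundle, the section, and cycles spanning $H^*_{\mathrm{alg}}(Y)$ over a smooth connected variety over $\Qbar$. After shrinking the base, all the hypotheses hold on every fiber. By (D) we may pass to a fiber over a $\Qbar$-point. There $\varphi$ is finite, because $\cO(1)$ is ample. So (F) holds and Proposition \ref{criterion} applies.
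\end{proof}

\subsection{Central fibers of linear quotients}
Let $\bH$ be a reductive group with a representation $T$ and a character $\eta$. Let $T_0\subset T$ be the null cone. Then $T_0\git_\eta\bH$ is the fiber over the vertex of the projective morphism
$$Q=T\git_\eta\bH\longrightarrow\mathrm{Spec}\,\CC[T]^{\bH}.$$
The next lemma is a form of Kirwan surjectivity.

\begin{Lemma}\label{core}
Suppose $\bH$ acts freely on $T_0^{ss}$. Then the rational cohomology of $F=T_0^{ss}/\bH$ is spanned by components of Chern characters of bundles associated to representations of $\bH$.
\end{Lemma}

\begin{proof}
Scaling on $T$ gives a $\CC^*$-action on $Q$ which covers a contracting action on the affine quotient. By properness, every orbit has a limit in $F$, and $H^*(Q)\to H^*(F)$ is an isomorphism.

The points of $T^{ss}$ with infinite stabilizer form a closed $\bH\times\CC^*$-invariant set. Its image in $Q$ is closed and $\CC^*$-invariant, and it misses $F$. So it is empty, and $H^*(Q,\QQ)=H^*_{\bH}(T^{ss},\QQ)$.

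In degree $j$ this group has weights $\geq j$ because $T^{ss}$ is smooth, and weights $\leq j$ because $F$ is projective. For an open subset of a smooth variety, the lowest weight part of the cohomology comes from the ambient variety \cite[3.2.17]{Del}. Applying this to finite-dimensional approximations of the Borel construction, we find that
$$H^*(B\bH,\QQ)=H^*_{\bH}(T,\QQ)\longrightarrow H^*(F,\QQ)$$
is surjective. The source is spanned by components of Chern characters of representations.
\end{proof}

\subsection{The fibers of $\varphi$}

\begin{Prop}\label{fibers}
If $Y=V\git_\theta\G$ and $E$ is convex, then \emph{(F)} holds.
\end{Prop}

\begin{proof}
Let $\G'=\G\times\CC^*$ act on $V'=V\oplus E^\vee$, with $\CC^*$ scaling $E^\vee$. Let $\chi$ be the projection of $\G'$ to $\CC^*$, and put $\eta=m\theta+\chi$ with $m\gg0$. By the Hilbert-Mumford criterion, the $\eta$-stable and $\eta$-semistable loci both equal
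$$V^\circ=V^s\times(E^\vee\setminus0).$$
The group $\G'$ acts freely on $V^\circ$, with quotient $P$.

An equivariant map $\sigma:V\to E$ gives the $\chi$-semi-invariant function $(v,e)\mapsto e(\sigma(v))$. By convexity these functions have no common zero on $V^\circ$. So $V^\circ\subset V'^{ss}(\chi)$, and there is a morphism
$$\rho:P\longrightarrow V'\git_\chi\G'.$$
Both $\rho$ and $\varphi$ pull back an ample bundle to a positive multiple of $\cO(1)$. They thus have the same Stein factorization, and their fibers have the same connected components. It suffices to treat the fibers of $\rho$.

We claim that
\begin{equation}\label{segment}
V'^{ss}(b\eta+c\chi)=V^\circ\qquad\text{for all } b>0,\ c\geq0.
\end{equation}
Points of $V^\circ$ are $\eta$-stable and $\chi$-semistable, so they are stable for $b\eta+c\chi$ by the Hilbert-Mumford criterion. Hence $P$ is open in the irreducible variety $V'\git_{b\eta+c\chi}\G'$. Being projective, it is the whole variety. The fiber of the quotient map through a stable point is a single orbit, and \eqref{segment} follows.

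Let $z$ be a $\Qbar$-point of $V'\git_\chi\G'$, and let $Z\subset V'^{ss}(\chi)$ be its reduced preimage. Choose a semi-invariant $u$, of weight a positive multiple of $\chi$, which is nonzero on $Z$. Then $Z$ is closed in the affine variety $V'_u$.

Consider a function on $Z$ which is semi-invariant of weight $b\eta$, with $b>0$. By reductivity it lifts to a semi-invariant on $V'_u$. After multiplication by a power of $u$, the lift is a semi-invariant on $V'$ of weight $b\eta+c\chi$. By \eqref{segment}, the $\eta$-semistable locus of the affine $\G'$-variety $Z$ is therefore contained in $Z\cap V^\circ$. The reverse inclusion is clear.

Let $\bH$ be the stabilizer of a point of the closed orbit in $Z$, and let $T$ be the normal representation there. Luna's slice theorem \cite{Luna} gives a $\G'$-isomorphism $Z\cong\G'\times_{\bH}T_0$. It follows that
$$Z\cap V^\circ\cong\G'\times_{\bH}T_0^{ss}(\eta|_{\bH}).$$
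So $\bH$ acts freely on $T_0^{ss}$, and the reduced fiber $\rho^{-1}(z)$ is $T_0^{ss}/\bH$. All these constructions can be made over $\Qbar$. Lemma \ref{core} finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}
Since $Y$ is projective, $V$ is its own null cone. Lemma \ref{core} then gives $H^*(Y,\QQ)=H^*_{\mathrm{alg}}(Y)$. By Lemma \ref{variable}, we have $H'(X)=H^*(X,\QQ)$. Theorem \ref{main} now follows from Propositions \ref{criterion} and \ref{fibers}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By the wall-crossing formula for virtual cycles \cite{Zhou}, each $\ke$-quasimap class is a finite rational linear combination of classes \eqref{classes}, pushed forward by maps forgetting markings. These push-forwards preserve Hodge classes, which proves $(i)$. Part $(ii)$ follows from Theorem \ref{main} and the splitting axiom. For $(iii)$, Petersen \cite{Pet1,Pet2} proved that all even cohomology of $\overline M_{1,n}$, and of $\overline M_{2,n}$ with $n<20$, is tautological.
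\end{proof}

\subsection{Remarks on the proof}

\subsubsection{Large monodromy}
If the monodromy on $\ker i_*$ is dense in the full symplectic or orthogonal group, its invariant tensors are generated by the Poincar\'e pairing. The Hodge property then follows from classical invariant theory, as in \cite{ABPZ}. The arithmetic argument is needed for smaller groups, for instance unitary or finite ones, whose invariant tensors need not be Hodge classes.

\subsubsection{Other targets}
Convexity gives the morphism $\varphi$ and controls its fibers. For a general quasimap target the equations can have a base locus, whose cohomology the argument does not control. We make no claim in that case.

\end{document}
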